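\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\FB}{\mathfrak{B}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\nod}{N^{\mathrm{nod}}}
\newcommand{\pt}{\mathsf{p}}
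\newcommand{\sx}{\mathsf{x}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\bps}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\dt}[1]{\langle #1\rangle^{\DT_4}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\str}{str}

\title[The GV/$\DT_4$ correspondence in all curve classes]
{The Gopakumar-Vafa/$\DT_4$ correspondence for holomorphic symplectic 4-folds in all curve classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express all reduced descendent $\DT_4$ invariants of one dimensional stable sheaves of Euler characteristic one on a projective holomorphic symplectic 4-fold through its reduced Gromov-Witten invariants of genus $0$, $1$ and $2$. The formulae are explicit and hold in every curve class. They prove the GV/$\DT_4$ conjecture of Cao, Oberdieck and Toda, remove its primitivity hypothesis, and cover the descendents for which no formula was proposed.

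The proof uses Pardon's universal curve counting and Karpov's canonical orientations to reduce to four geometries. Along the way we compute the $\DT_4$ invariants of the cotangent bundle of $\BP^2$ in all degrees.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Gopakumar-Vafa invariants}
Let $X$ be a smooth projective 4-fold with a holomorphic symplectic form $\sigma$, and let $\beta\in H_2(X,\BZ)$ be effective. The ordinary virtual class of $\Mbar_g(X,\beta)$ is zero, and curves are counted by a reduced class of dimension $2-g$. Let $\pi\colon\CC\to\Mbar_g(X,\beta)$ be the universal curve, $f$ the universal map and $\omega=c_1(\omega_\pi)$. We put
\[
\kappa_a(\gamma)=\pi_*(\omega^a f^*\gamma),\qquad
\br{\kappa_{a_1}(\gamma_1)\cdots\kappa_{a_n}(\gamma_n)}_{g,\beta}
=\int_{[\Mbar_g(X,\beta)]^{\mathrm{red}}}\prod_i\kappa_{a_i}(\gamma_i).
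\]
If $n=1$ or all $a_i=0$, these are the usual Gromov-Witten invariants. The \emph{weight} of such a bracket is $w=3g-3+\sum_i(1-a_i)$. We remove multiple covers by the rule
\begin{equation}\label{eq:bps}
\bps{\kappa_{a_1}(\gamma_1)\cdots\kappa_{a_n}(\gamma_n)}_{g,\beta}
=\sum_{k\mid\beta}\mu(k)\,k^{w}\,\br{\kappa_{a_1}(\gamma_1)\cdots\kappa_{a_n}(\gamma_n)}_{g,\beta/k},
\end{equation}
where $\mu$ is the M\"obius function, and extend linearly to sums of monomials. In both kinds of bracket, inserting $\kappa_0(\theta)$ with $\theta\in H^2(X)$ multiplies by $\theta\cdot\beta$. Using the K\"unneth decomposition of the diagonal $\Delta$, set
\[
\sx=\kappa_0(c_2),\qquad \nu=\tfrac12\big(\kappa_0\kappa_0(\Delta)-\kappa_1(c_2)-\kappa_3(1)\big).
\]
For a list $\bg=(\gamma_1,\dots,\gamma_n)$, possibly empty, write $\kappa_0(\bg)=\prod_i\kappa_0(\gamma_i)$.

\begin{defi}\label{def:gv}
For any effective class $\beta$, we define
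\begin{align*}
n_{0,\beta}(\bg)&=\bps{\kappa_0(\bg)}_{0,\beta},\qquad\quad
\nod_\beta(\bg)=\bps{\nu\,\kappa_0(\bg)}_{0,\beta},\\
n_{1,\beta}(\bg)&=\bps{\kappa_0(\bg)}_{1,\beta}+\tfrac1{24}\bps{\sx\,\kappa_0(\bg)}_{0,\beta},\\
n_{2,\beta}(\bg)&=\bps{\kappa_0(\bg)}_{2,\beta}+\tfrac1{24}\bps{\sx\,\kappa_0(\bg)}_{1,\beta}
+\tfrac1{2\cdot24^2}\bps{\sx^2\kappa_0(\bg)}_{0,\beta}-\tfrac1{24}\nod_\beta(\bg).
\end{align*}
\end{defi}

In genus $0$, and for primitive $\beta$ in genus $1$ and $2$, this recovers the Gopakumar-Vafa invariants of Cao, Oberdieck and Toda \cite[\S2.3]{COT}. The exponent in \eqref{eq:bps} is the one in Oberdieck's multiple cover conjecture \cite{Ob}, which we do not assume.

\subsection{GV/$\DT_4$ correspondence}
Let $M_\beta$ be the moduli space of one dimensional stable sheaves $F$ on $X$ of class $\beta$ with $\chi(F)=1$. Let $\BF$ be the universal sheaf, normalized so that $\det R\pi_*\BF$ is trivial, where $\pi\colon M_\beta\times X\to M_\beta$. Given an orientation and an ample class $H$, Kiem and Park \cite{KiP} define a reduced virtual class of dimension $2$. We write $\dt{-}_\beta$ for the integral over this class of a polynomial in the descendents
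\[
\tau_k(\gamma)=\pi_*\big(\ch_{3+k}(\BF)\cdot\gamma\big).
\]

The conjecture \cite[Conj.~3.2]{COT} consists of (i) below for all $\beta$, together with (ii) for empty $\bg$ and (v), both for primitive $\beta$. Its main evidence is the computation of the $\DT_4$ invariants of a product of two $K3$ surfaces in classes from one factor \cite[Thm.~6.8]{COT}. We extend that computation to every $X$ and every $\beta$.

\begin{thm}\label{thm:main}
Let $X$ be a projective holomorphic symplectic 4-fold and $\beta$ any effective class. There is an orientation of $M_\beta$ such that, for all $\alpha,\alpha'\in H^*(X)$ and all lists $\bg$,
\begin{align}
\dt{\tau_0(\bg)}_\beta&=n_{0,\beta}(\bg),\tag{i}\\
\dt{\tau_1(\alpha)\tau_0(\bg)}_\beta&=-\tfrac12\bps{\kappa_1(\alpha)\kappa_0(\bg)}_{0,\beta}-n_{1,\beta}(\alpha,\bg),\tag{ii}\\
\dt{\tau_1(\alpha)\tau_1(\alpha')\tau_0(\bg)}_\beta&=\tfrac14\bps{\kappa_1(\alpha)\kappa_1(\alpha')\kappa_0(\bg)}_{0,\beta}-n_{1,\beta}(\alpha\alpha',\bg)\tag{iii}\\
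&\qquad+\tfrac1{12}\nod_\beta(\alpha,\alpha',\bg)+2\,n_{2,\beta}(\alpha,\alpha',\bg),\notag\\
\dt{\tau_2(\alpha)\tau_0(\bg)}_\beta&=\tfrac1{12}\bps{\kappa_2(\alpha)\kappa_0(\bg)}_{0,\beta}-\tfrac1{12}n_{0,\beta}(\alpha c_2,\bg)\tag{iv}\\
&\qquad+\tfrac1{12}\nod_\beta(\alpha,\bg)+n_{2,\beta}(\alpha,\bg),\notag\\
\dt{\tau_3(1)+\tfrac1{12}\tau_1(c_2)}_\beta&=-n_{2,\beta}.\tag{v}
\end{align}
The orientation is the canonical one of Theorem~\ref{thm:or}, up to a sign independent of $X$ and $\beta$.
\end{thm}

\begin{cor}[\S\ref{sec:all}]\label{cor:main}
The conjecture \cite[Conj.~3.2]{COT} holds. All descendent $\DT_4$ invariants of $X$, in all curve classes, are explicit linear combinations of reduced Gromov-Witten invariants. In particular they do not depend on $H$.
\end{cor}

Formula (iv) is the relation between $\tau_2(\theta)$ and the genus $2$ invariant asked for in \cite[Rmk.~3.3]{COT}.

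\begin{rmk}
For imprimitive $\beta$, the numbers $n_{1,\beta}$ and $\nod_\beta$ need not be integers (see \S\ref{sec:P2}). They are the extensions for which the correspondence keeps its shape. We do not address the genus $1$ integrality conjecture of \cite{COT}.
\end{rmk}

\subsection{Strategy and earlier work}
As in \cite{BL,MP}, reduced invariants are invariants of a one parameter family. We regard it as a family of Calabi-Yau 4-folds and use the method of Pardon \cite{Pa}, which was inspired by Ionel and Parker \cite{IP}. The simplicial bases, the graph trick, the regluing deformations and the filtration by multiplicity are his.

The closest earlier work is by Karpov and Thimm \cite{KT}. They adapt the method to Calabi-Yau 4-folds and prove the Gromov-Witten/stable pairs correspondence with primary insertions. Volume preserving regluing, plumbing of nodal curves, and reduction to the topology of a space of normal bundles all appear there. For one dimensional sheaves on local $\BP^2$, see Cao \cite{Cao}. These results concern ordinary invariants, which vanish for our $X$.

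The argument of \cite{KT} involves curves of codimension at most $1$ in the sense of \S\ref{sec:taut}. We need codimension $2$, and marked points to carry the descendents. Section~\ref{sec:ideal} proves the required structure theorem. Its terms from reducible curves vanish on a symplectic 4-fold. Ten coefficients remain for each multiplicity, and they are fixed by the four geometries of Section~\ref{sec:ex}.

Besides the formalism of \cite{Pa} and the computations of \cite{COT}, the proof depends on the orientation theorem of Karpov's recent preprint \cite{Ka1}. We state it as Theorem~\ref{thm:or} and do not reprove it.

\subsection*{Notation and convention}
(Co)homology has rational coefficients. We write $T$ for the tangent bundle of $X$, or the relative tangent bundle of a family, and $c_i=c_i(T)$. The class of a point is $\pt$. A sum over $k\mid\beta$ runs over all pairs $(k,\beta')$ with $k\beta'=\beta$. References to \cite{COT} count its introduction as Section~1.

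\section{Virtual classes in families}
In this section we set up the two theories for analytic families and recover the reduced invariants from them.

\subsection{Families and cycles}
A \emph{family} over an analytic space $B$ is a separated submersion $\CX\to B$ of relative dimension $4$ with a nowhere vanishing relative holomorphic $4$-form $\Omega$. The fibers need not be compact.

For a finite simplicial complex $P$, let $P_\BC$ be the germ along $P$ of the union of its complexified simplices \cite[\S2]{Pa}. A family over $P$ means a family over $P_\BC$. Families pull back along \emph{piecewise analytic} maps, that is, maps which are real analytic on each closed simplex. Thus a family over a complex manifold, or over $P_\BC\times\BC^m$, restricts to compact polyhedra in the base. We pass to such polyhedra without comment.

We glue families in two ways. A germ of a family along a compact Hausdorff set, given by compatible charts, has a separated representative. Also, if families over subcomplexes $P_1,P_2$ are identified over $P_1\cap P_2$ near a compact set, they glue after we delete the unidentified parts over $P_1\cap P_2$.

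For a family over $P$, let $Z$ be the space of triples $(z,x_1,x_2)$. Here $z\ne0$ is a compact effective $1$-cycle with connected support $|z|$ in a fiber over $P$, and $x_1,x_2\in|z|$. Let $b\colon Z\to P$ be the projection and $\BD_P$ the dualizing complex of $P$. For locally closed $Y\subset Z$ put
\[
\CH(Y)=H^2_c(Y,b^*\BD_P).
\]
If $Y$ is closed in $U$, the sequence
\begin{equation}\label{eq:exact}
\CH(U\setminus Y)\to\CH(U)\to\CH(Y)
\end{equation}
is exact. The group $\CH(Y)$ pairs with $H^{-2}(Y,b^!\BQ)$, the group of bivariant classes of relative complex dimension $1$.

A \emph{problem} is a family with an element $\xi\in\CH(Z)$. Problems are added by disjoint union. A \emph{natural class} assigns to each family a bivariant class of relative dimension $1$ on $Z\to P$, compatibly with base change and with open embeddings preserving $\Omega$. It suffices to give it compatibly on relatively compact open subsets of $Z$.

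Two problems are \emph{equivalent} if every natural class has the same value on both. Pushing $\xi$ forward along a map of bases gives an equivalent problem. So does deleting a closed subset of $\CX$ which misses the cycles in a support of $\xi$.

\subsection{Gromov-Witten classes}
The relative intrinsic normal cone of an analytic morphism has a relative fundamental class. It is defined by specialization and is compatible with base change. For the stack $\Mbar_{g,n}(\CX/B)$ of non-constant stable maps to the fibers, it yields a virtual class of relative dimension $1-g+n$. This stack is proper over the space of cycles, and its virtual class is compatible with base change, open embeddings and fiber products over $B$. We refer to \cite{Pa} and \cite[\S3]{KT}.

\subsection{$\DT_4$ classes}
Let $M\to B$ parametrize compactly supported pure one dimensional sheaves $F$ on the fibers such that $\chi(F)=1$ and $\chi(F')\leqslant0$ for all $F'\subsetneq F$. Locally, $M$ is a free quotient of an open subset of a relative Douady space by a projective linear group. Over a small open set of cycles, all these sheaves live on a single thickening of the universal support, which is projective over that open set. The projective theory therefore shows that $M$ is Hausdorff and proper over the space of cycles. Since $\chi=1$, there is a normalized universal sheaf $\BF$.

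We use Karpov's canonical orientations in the following form. It is the relative, compactly supported version of the canonical orientation of Joyce and Upmeier \cite{JU} for classes with vanishing $c_1$ and $c_2$.

\begin{thm}[Karpov \cite{Ka1}]\label{thm:or}
Let $\BF$ be a flat family of compactly supported one dimensional sheaves on an analytic family of Calabi-Yau 4-folds. Then $R\mathcal{H}om_\pi(\BF,\BF)$, with its Serre duality pairing, has a canonical orientation. It is compatible with base change and with open embeddings preserving $\Omega$.
\end{thm}

Analytic virtual classes of Borisov-Joyce type are constructed in \cite{Ka2}. We work instead with the cone description of Oh and Thomas \cite{OT1,OT2}, which compares directly with the reduced class. Let $\BE=\big(\tau^{[1,3]}R\mathcal{H}om_\pi(\BF,\BF)\big)[1]$. The Atiyah class gives a relative obstruction theory \cite{BF}, hence an embedding of the cone $\mathfrak{c}_{M/B}$ in $h^1/h^0(\BE)$.

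\begin{lem}\label{lem:iso}
For every $F\in M$, the Serre quadratic form vanishes on the image of $\mathfrak{c}_{M/B}$ in $\Ext^2(F,F)$.
\end{lem}
\begin{proof}
By curve selection, a non-zero vector $o$ in the image comes from an arc in $B$ with parameter $t$. It is the obstruction to extending some deformation $F_k$ of $F$ over $\BC[t]/t^k$ to the next order. Work modulo $t^{2k+1}$, on a small neighborhood $U$ of the support which retracts onto it. Trivialize the family smoothly, so that it is given by complex structures on $U$ and closed $4$-forms $\Omega_t$.

Represent $F_k$ by a flat antiholomorphic superconnection on a finite graded smooth bundle \cite{Bl}. Lift it to a superconnection $A$ of total degree one, with coefficients in all forms and defined modulo $t^{2k+1}$. Off the support the underlying complex is acyclic, so flat lifts are unobstructed there. Using a cut-off function, we may take $A$ flat outside a compact set.

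The $(0,*)$-part of $A^2$ is $t^k\tilde o+O(t^{k+1})$, where $\tilde o$ is a compactly supported representative of $o$. The $4$-form $\str(A^4)$ is closed and compactly supported. The form $\Omega_t$ is exact because $H^4(U)=0$. Hence
\[
0=\int_U\str(A^4)\wedge\Omega_t=t^{2k}\int_U\str(\tilde o^2)\wedge\Omega_0.\qedhere
\]
\end{proof}

Over a relatively compact open subset of $M$, tensor $\BE$ with the sheaf of continuous functions. It then has a self-dual representative $E_0\to E\to E_0^\vee$ by continuous vector bundles, as in \cite[\S4]{OT1}. The cone pulls back to a cone $C\subset E$. As an $E_0$-torsor over $\mathfrak{c}_{M/B}$, it has a relative fundamental class $[C/B]$.

Choose a positive real form $E_\BR$ of $E$. Orient it so that the real part identifies it with any positively oriented maximal isotropic subspace. By Lemma~\ref{lem:iso}, the map $\mathrm{Re}\colon C\to E_\BR$ vanishes only on the zero section. We define
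\begin{equation}\label{eq:vir}
[M/B]^{\vir}=\mathrm{Re}^*\big(\mathrm{Thom}(E_\BR)\big)\cap[C/B].
\end{equation}
This class has relative dimension $1$.

Two choices are related by homotopies and by adding summands $K\to K\oplus K^\vee\to K^\vee$. Such a summand replaces $C$ by $C\times K$ and does not change \eqref{eq:vir}. The class is compatible with base change and open embeddings because the cone class and the orientation are. In the algebraic case, this Thom class construction agrees with the square root Euler class by \cite{OT2}.

\subsection{Reduced classes}
In this subsection $X$ is a projective holomorphic symplectic 4-fold or $T^*\BP^2$. Let $\delta_H\in H^1(X,T)$ be the class whose contraction with $\sigma$ is $H$. Let $\CX\to D$ be a deformation over a disc with Kodaira-Spencer class $\delta_H$. For projective $X$ it exists by unobstructedness. For $T^*\BP^2$ we take $\Tot(\CO_{\BP^2}(-1)^3)\to\BC$, given by the Euler sequence.

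\begin{prop}\label{prop:red}
Near the central fiber, the relative moduli spaces of maps and of sheaves equal those of $X$. Their relative virtual classes, capped with $[D]$, are the reduced classes.
\end{prop}
\begin{proof}
For projective $X$, the period $\int_\beta\sigma_t$ has a simple zero at $t=0$, since $H\cdot\beta\neq0$. It vanishes on the relative moduli spaces, which gives the first claim. For $T^*\BP^2$, the negativity of $\CO(-1)^3$ shows that both spaces are those of $\BP^2$. So the relative cone is the product of the absolute cone and $T_0D$.

For sheaves, $T_0D$ maps to the line spanned by the obstruction $e=\delta_H\lrcorner\,\mathrm{At}(F)$. Let $s\colon\Ext^2(F,F)\to\BC$ be the semiregularity map paired with $\sigma$. It vanishes on the absolute cone, and $s(e)$ is a non-zero multiple of $H\cdot\beta$ \cite{BF,KiP}. By Lemma~\ref{lem:iso}, $e$ is isotropic and orthogonal to the absolute cone.

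Thus $e$ and the vector dual to $s$ span a non-degenerate plane in $E$. The absolute cone lies in its orthogonal complement $E'\cong e^\perp/e$. The real part maps $\BC e$ isomorphically onto the real form of the plane. Hence \eqref{eq:vir} is the localized square root Euler class of $E'$ on the absolute cone, which is the reduced class of \cite{KiP}.

For maps, the cosection takes $f^*\delta_H$ to $H\cdot\beta$. The same cancellation gives the reduced class, as in \cite{MP}.
\end{proof}

The pointed cycles of class $\beta$ in $X$ form a compact open subset $Z_\beta$ of the space $Z$ of this family, and $\CH(Z_\beta)=H^4(Z_\beta)$. Let $\gamma/z$ be the slant product of $\gamma$ with the universal cycle. It pulls back to $\tau_0(\gamma)$ and to $\kappa_0(\gamma)$. We call a degree $4$ class
\[
\xi(X,\beta;\alpha,\alpha';\bg)=x_1^*\alpha\cdot x_2^*\alpha'\cdot\prod_i(\gamma_i/z)
\]
a \emph{symplectic problem}.

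\begin{lem}\label{lem:omega}
Let $\theta$ be a divisor class with $e=\theta\cdot\beta\ne0$. In genus $0$ brackets $\br{-}_{0,\beta}$, one may replace $\omega$ by $\kappa_0(\theta^2)/e^2-2f^*\theta/e$. In particular $\kappa_2(1)$ may be replaced by $0$.
\end{lem}
\begin{proof}
The two classes agree on a $\BP^1$-bundle. In general they differ by boundary divisors along which the map splits into two non-constant parts \cite{LP}. The reduced class vanishes on these by the splitting formula (compare \cite[Lem.~2.1]{COT}). Squaring and pushing forward gives the last claim.
\end{proof}

\section{Reduction to the ideal geometry}\label{sec:ideal}
We show that a problem is determined up to equivalence by a short list of Gromov-Witten invariants.

\subsection{Tautological classes}\label{sec:taut}
Let $(z,x_1,x_2)$ have nodal support. Its \emph{type} $\tau$ is its dual graph, decorated with the genus $g_v$ and multiplicity $a_v$ of each component, and with the vertex or edge carrying each marking. The two markings may coincide. If the graph has $r$ vertices and first Betti number $h$, the \emph{codimension} of $\tau$ is
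\[
c(\tau)=(r-1)+\sum_vg_v+2h+\#\{\text{markings at nodes}\}.
\]
A pointed cycle is \emph{ideal} if it is nodal with $c(\tau)\leqslant2$. The supports of ideal cycles are as follows.
\begin{itemize}
\item $c=0$: a smooth rational curve.
\item $c=1$: a smooth elliptic curve, or two rational curves meeting once.
\item $c=2$: a smooth genus $2$ curve, a one-nodal rational curve, a chain of three rational curves, a rational curve meeting an elliptic curve, or two rational curves with a marking at the node.
\end{itemize}

For an ideal type, take the product over $B$ of the $\Mbar_{g_v,\mathrm{val}(v)}(\CX/B)$. Impose the diagonal condition at each edge, and add a point of the $v$-th universal curve for each marking at a vertex $v$. The result $\CM_\tau$ has a virtual class of relative dimension $3-c(\tau)$. It maps properly to $Z$ through the cycle $\sum_v a_vf_*[C_v]$. Let $S_\tau\subset\CM_\tau$ be the open locus of embedded curves of type $\tau$.

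For $r\geqslant2$, the \emph{split classes} are the pushforwards to $Z$ of this virtual class. If $c(\tau)=1$, we first insert the cotangent class of either branch of the node, or the class $\sx$ of either component.

The \emph{linear classes} $L_{i,k}$, for $k\geqslant1$, come from the square $\CC\times\CC$ of the universal curve over $\Mbar_g(\CX/B)$. We cap its virtual class with the insertion below and push forward through the cycle $k\,f_*[C]$.
\[
\begin{array}{c|ccccccccccc}
i&1&2&3&4&5&6&7&8&9&10&11\\\hline
g&0&0&1&0&0&0&0&0&1&2&0\\
&\omega_1\omega_2&\omega_2\sx&\mathrm{diag}&\omega_1\sx&\sx^2&\kappa_1(c_2)&\kappa_3(1)&\kappa_0\kappa_0(\Delta)&\sx&1&\kappa_0(c_3)
\end{array}
\]
Here ``diag'' means the virtual class of $\CC\subset\CC\times\CC$. The class $\kappa_0\kappa_0(\Delta)$ is defined by the Thom class of the diagonal in $\CX\times_B\CX$. Split and linear classes are natural.

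\begin{thm}\label{thm:structure}
A problem on which all split and linear classes vanish is equivalent to zero.
\end{thm}

\subsection{Levels}
Let $a(z)$ be the non-increasing sequence of multiplicities of $z$, padded with zeros. For $p\in|z|$, consider the maps to $(\BC^2,0)$ which are finite and generically injective on the germ $(|z|,p)$. Let $\delta_p$ be the least $\delta$-invariant of an image, and put $\delta(z)=\sum_p\delta_p$. For nodal support this is the number of nodes. The \emph{level} of $z$ is $(a(z),\delta(z))$. The lexicographic order on levels is a well-order.

\begin{lem}\label{lem:level}
\begin{enumerate}
\item[(a)] Let $z=\sum a_vz_v$ with $z_v\ne0$ effective and $a_1\geqslant a_2\geqslant\cdots$. Then $a(z)\geqslant(a_v)$, with equality only if the $z_v$ are distinct integral curves.
\item[(b)] The level is upper semicontinuous. On a level set, $|z|$ and its normalization vary continuously.
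\end{enumerate}
\end{lem}
\begin{proof}
(a) The largest multiplicity of $z$ is at least $a_1$. If it equals $a_1$, each $z_v$ with $a_v=a_1$ is reduced and shares no component with another $z_w$. So $a_1$ occurs in $a(z)$ at least as often as in $(a_v)$. If it occurs equally often, these $z_v$ are integral. Remove them and repeat.

(b) Let $z_j\to z$. After passing to a subsequence, $a(z_j)$ is constant and each component converges to a non-zero cycle. By (a), $a(z)\geqslant a(z_j)$. In case of equality, $|z_j|\to|z|$ as cycles, component by component.

In that case, extend optimal projections at the singular points of $|z|$ to the nearby fibers. The images of $|z_j|$ are deformations of reduced plane curves. Let $\delta'_j\geqslant\delta(z_j)$ be their total $\delta$-invariant. The genus formula gives $\delta(z)-\delta'_j=G(z_j)-G(z)$, where $G$ is the total geometric genus. The genus of each component is lower semicontinuous, so $\delta(z_j)\leqslant\delta(z)$. If equality holds, all genera are constant. The stable limit of the normalizations is then the normalization of $|z|$.
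\end{proof}

It follows that the ideal cycles are open in each level set, with locally constant dual graph. Also, $S_\tau$ is a finite covering of the locus of type $\tau$.

\subsection{Transversality}
Consider a family over $P_\BC\times D$, where $D\subset\BC^m$ is open. A cycle with reduced support $C$ is \emph{regular} if the Kodaira-Spencer map $\BC^m\to H^1(C,T|_C)$ is surjective.

\begin{lem}\label{lem:dim}
Regularity is open on each level set. On the regular part of a level set:
\begin{enumerate}
\item[(a)] $S_\tau\to P$ is a submersion with complex fibers of dimension $m+3-c(\tau)$, and its virtual class is the orientation class;
\item[(b)] the non-ideal pointed cycles have real dimension at most $2m$ in each fiber over $P$.
\end{enumerate}
\end{lem}
\begin{proof}
Near a reduced cycle, the universal support is proper with generically reduced fibers of dimension one. Embedded points do not affect $H^1$, and $R^1$ commutes with base change. So the cokernel of the Kodaira-Spencer map is the fiber of a coherent sheaf. Openness follows from Lemma~\ref{lem:level}(b).

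For a partial normalization $C'\to C$, the map $H^1(C,T)\to H^1(C',T)$ is onto. So maps from any smooth equisingular family of curves $C'$ are unobstructed relative to $P_\BC$. Suppose the singularities of $C'$ have total $\delta$-invariant $\delta'$, and are specified by $s$ parameters on the normalization. Counting the markings, the space of maps has relative dimension at most
\[
m+\sum_v(1-g_v)+s-4\delta'+2 .
\]
For $C'=C$ nodal, the dimension is exactly $m+3-c(\tau)$. Applied to the normalization and to $C$, this shows that the product defining $\CM_\tau$ is smooth of the expected dimension and transverse to the diagonals. This proves (a), and (b) for nodal curves.

Otherwise, start with the seminormalization, whose singular points have $m_p$ branches. The bound is $m+3-c$, where
\[
c=(r-1)+\sum_v g_v+2h+\sum_p(m_p-2),\qquad h=\sum_p(m_p-1)-(r-1)\geqslant0 .
\]
If some $m_p\geqslant3$, then $(r-1)+h\geqslant2$ and so $c\geqslant3$. If not, $C$ has a singular branch or two tangent branches. Add a cusp or a tacnode to $C'$ accordingly. This raises $\delta'$ by one and $s$ by at most one, so it lowers the bound by at least $3$.
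\end{proof}

\begin{lem}\label{lem:trans}
Let $K\subset Z$ be a compact set of level at most $\ell$ which injects into $P$. After subdividing $P$, there is a family over some $P_\BC\times D$ with the following properties. Its restriction to $P_\BC\times0$ is a neighborhood in $\CX$ of the cycles of $K$, and all cycles of level $\ell$ in $K$ are regular.
\end{lem}
\begin{proof}
Start with $m=0$. Suppose that the compact set $R$ of irregular cycles of level $\ell$ in $K$ lies over a subcomplex $Q$ of dimension $k$. We add parameters so as to lower $k$.

For $z_0\in R$, choose a smooth point on each component of $|z_0|$. Around these points choose disjoint relative charts $\{|u|<4,\,|y|<4\}\subset\BC\times\BC^3$, in which $|z_0|=\{y=0\}$ and $\Omega$ is constant. Since $K$ is compact and injects into $P$, all cycles of $K$ over a small neighborhood of $b(z_0)$ are close to $z_0$. They meet the charts only in $|y|<1$. For those of level $\ell$, each component is a graph over the $u$-disc in its chart.

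Subdivide $P$ finely, and then once more barycentrically. For each $k$-simplex of $Q$ in the first subdivision which meets $b(R)$, consider the star of its barycenter. The open stars are disjoint, and each closed star lies in one of the neighborhoods above. Let $\lambda$ be the barycentric coordinate of its center.

Over the closed star, remove $\{|u|\leqslant1,|y|\leqslant3\}$ from each chart. Glue in $\{|u|<2,|y|<1\}$ by
\[
(u,y)\mapsto\Big(u+g_0,\ \frac{y_1}{1+g_0'}+g_1,\ y_2+g_2,\ y_3+g_3\Big),\qquad g_i(u)=\lambda\sum_{j=1}^{J}t_{ij}u^{-j}.
\]
The gluing is made where $|u|>\frac12$ and $|u+g_0|>1$. It preserves $\Omega$. For small new parameters $t_{ij}$ it is injective with closed graph, so the result is separated. Where $\lambda=0$ or $t=0$, we get an open subset of the old family containing the cycles of $K$. We can therefore glue to the old family along the links.

The new Kodaira-Spencer classes span $\lambda$ times all principal parts of order less than $J$ at $u=0$. These generate $H^1(C,T|_C)$ for large $J$, and one $J$ suffices by openness and compactness. So the cycles of $R$ over the open $k$-simplices become regular. Regular cycles stay regular. The irregular ones now lie over a complex of dimension $k-1$.
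\end{proof}

\subsection{Linear models}
For an ideal type $\tau$, let $\FB_\tau$ be the smooth algebraic stack of the following data:
\begin{itemize}
\item a pointed nodal curve of type $\tau$, with normalization $\tilde C$;
\item a rank $3$ bundle $V$ on $\tilde C$ with $\det V\cong\omega_{\tilde C}$, so that $\Tot(V)$ has a volume form;
\item for each node, a volume preserving isomorphism between the tangent spaces of $\Tot(V)$ at its two preimages, under which the two tangent lines of $\tilde C$ are distinct.
\end{itemize}
The normal bundle of $\tilde C$ defines a map $S_\tau\to\FB_\tau$. It requires a splitting of the normal sequence at the preimages of the nodes, which is a contractible choice.

\begin{lem}\label{lem:coh}
The group $H^{4-2c(\tau)}(\FB_\tau)$ is spanned by $1$ if $c(\tau)=2$. Otherwise it is spanned by:
\begin{itemize}
\item $\omega_1\omega_2$, $\omega_1\sx$, $\omega_2\sx$, $\sx^2$, $\kappa_1(c_2)$, $\kappa_3(1)$ and $\kappa_0(c_3)$ for a smooth rational curve;
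\item $\sx$ and the diagonal for a smooth elliptic curve;
\item the two cotangent classes at the node and the two classes $\sx$ for two rational curves.
\end{itemize}
\end{lem}
\begin{proof}
On a fixed curve, the stack of bundles with fixed determinant is connected. Its cohomology is generated by the K\"unneth components of $c_2(V)$ and $c_3(V)$ \cite{AB}. In particular $H^1=0$ and $H^2$ is spanned by $\sx$. The gluing data at a node form the complement of a codimension $3$ subvariety in $\mathrm{SL}_4$, which is $2$-connected. So $\FB_\tau$ is connected.

For an unmarked rational curve, apply Leray-Hirsch over $B\mathrm{PGL}_2$, whose cohomology is generated by $\kappa_3(1)$. Since $c(T)=c(V)(1-\omega)$, we find $\sx$ in degree $2$ and $\sx^2,\kappa_1(c_2),\kappa_3(1),\kappa_0(c_3)$ in degree $4$. Each marked point adds a $\BP^1$-bundle with basis $1,\omega_i$. This proves the first case. It also proves the third, where the markings move in affine lines.

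For the second case, the base is the universal curve over $M_{1,1}$. It has $H^1=0$, and $H^2$ is spanned by the zero section.
\end{proof}

\begin{lem}\label{lem:surgery}
For a family over $P_\BC\times D$, let $\rho$ be a homology class of the regular part of $S_\tau$ which maps to zero in $H_*(\FB_\tau)$. Then the family extends to a larger base over which $\rho$ vanishes in $H_*(S_\tau)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:dim}(a) and analytic approximation, $\rho$ comes from a piecewise analytic map $Q\to S_\tau$, with $Q$ a finite complex and $Q\to P$ simplicial. Pull the family back to the mapping cylinder of $Q\to P$, and translate the coordinates of $\BC^m$ by a piecewise analytic function. Then $Q$ is a subcomplex of the base, and $\rho$ comes from a section of $S_\tau$ over $Q$.

Every genus $1$ component of an ideal type carries a marking or a node. So $\FB_\tau$ is exhausted by quotients of smooth varieties by linear groups, and these are approximated by smooth varieties. Hence $Q\to\FB_\tau$ extends piecewise analytically to a finite complex $W\supset Q$ in which the class of $\rho$ bounds. It suffices to extend the germ of the family along its curves from $Q\times1$ to
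\[
W'=(Q\times[0,1])\cup_{Q\times0}W .
\]

Pull this germ back to the normalization. We obtain a germ $\tilde X$ along $\tilde C$ and, for each node, a volume preserving isomorphism between the germs of $\tilde X$ at two points. Conversely, such data glue to a germ along a nodal curve whenever the two tangent lines are distinct.

Over $Q\times[0,1]$, take the deformation of $\tilde X$ to the normal bundle $\Tot(V)$, with parameter $s$ and volume form $s^{-3}\Omega$. Over $W$, take $\Tot(V)$. The splittings and the map to $\FB_\tau$ provide $1$-jets of gluing isomorphisms over all of $W'$.

We extend the isomorphisms themselves one simplex at a time. Choose coordinates $w_1,\dots,w_4$ with standard volume form at both points. By Cartan's Theorem~B, the family of germs extends from the boundary of the simplex with the prescribed $1$-jet. Let $\mathrm{Jac}$ be its Jacobian, and precompose with the inverse of
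\[
w\mapsto\Big(\int_0^{w_1}\mathrm{Jac}\,dw_1,\ w_2,\ w_3,\ w_4\Big).
\]
The result preserves volume. Its $1$-jet and its boundary values are unchanged. Finally, attach the resulting family over $W'$ along $Q\times1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}
The level attains a maximum $\ell$ on a compact support of $\xi$. Divide the level set of $\ell$ into finitely many strata, in the following order. The non-ideal locus comes first. The ideal types follow by increasing total genus, a type with a marking at a node preceding the others with the same graph.

Let $Y$ be a stratum, and let $U$ be the union of $Y$, the later strata and all lower levels. Then $U$ is open and $Y$ is closed in $U$. Since levels are well-ordered, it suffices to show that if $\xi\in\CH(U)$, then it is equivalent to a problem in $\CH(U\setminus Y)$ for some family.

\medskip\noindent\textbf{Step 1: Regularization.}
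Lift $\xi$ to a class supported on a compact set $K\subset U$. Choose a continuous $\varphi\colon Z\to(-1,1)^N$ which is injective on $K$, and pull the family back to $P\times[-1,1]^N$. The Gysin image of $\xi$ under the graph of $\varphi$ is independent of $\varphi$, because the Gysin map is inverse to integration along $(-1,1)^N$. Comparison with $\varphi=0$ shows that it is equivalent to $\xi$. Its support injects into the new base, which we call $P$ again.

Now apply Lemma~\ref{lem:trans} and push forward along $P\times0\subset P\times D$. We get an equivalent problem supported on a copy of $K$. This copy has an open neighborhood $U'\subset U$ in which all cycles of level $\ell$ are regular. By \eqref{eq:exact}, it suffices that $\xi$ restricts to zero in
\[
\CH(Y\cap U')=H_c^{2m+2}(Y\cap U',b^*\BD_P).
\]

If $Y$ is the non-ideal locus, this group vanishes. Indeed, over an open $j$-simplex the set has dimension at most $2m+j$ by Lemma~\ref{lem:dim}(b), while $\BD_P$ lives in degrees at most $-j$.

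Let $Y$ have type $\tau$. In any family, put
\[
\rho(\xi)=\xi|_{S_\tau}\cap[S_\tau]^{\vir}\in H_{4-2c(\tau)}(S_\tau).
\]
This class lifts to the homology of the preimage of $K$. By base change, regularization does not alter the lift. Over $U'$, the cap product is the Poincar\'e duality isomorphism by Lemma~\ref{lem:dim}(a). Pullback along the finite covering $S_\tau\to Y$ is injective.

So it suffices to find an equivalent problem in $\CH(U)$ with $\rho(\xi)=0$. We can then choose $K$ so large that the lift vanishes, and regularize. By one preliminary regularization and Lemma~\ref{lem:surgery}, it is enough to show that $\rho(\xi)$ maps to zero in $H_*(\FB_\tau)$.

\medskip\noindent\textbf{Step 2: Types whose graph is a tree.}
We claim that the preimage of $U$ in $\CM_\tau$ is $S_\tau$. Take a point of the preimage, with cycle $z$. By Lemma~\ref{lem:level}(a), the $C_v$ map with degree one onto distinct integral curves. Connectedness gives $\delta(z)\geqslant r-1$, so $z$ has level $\ell$.

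Since $z\in U$, it is nodal with $r-1$ nodes and total genus at least $\sum g_v$. So no genus is contracted, and the edges map to distinct nodes. Stability then excludes contracted components. A marking at a vertex cannot map to a node, as that stratum is earlier. This proves the claim.

By the claim, the pairings of $\rho(\xi)$ with the classes of Lemma~\ref{lem:coh} are values of split or linear classes on $\xi$. These vanish by hypothesis.

\medskip\noindent\textbf{Step 3: The nodal rational curve.}
Let its multiplicity be $k$. A genus $0$ map whose $k$-fold cycle occurs in $U$ is an immersion of $\BP^1$ with at most one node. The preimage of $\Delta$ in $\CC\times\CC$ is therefore the disjoint union of the diagonal and the locus of ordered branches of a node. The diagonal has excess bundle $f^*T/T_\pi$, with Euler class $\omega^3+\omega c_2+c_3$. Hence
\[
\deg\rho(\xi)=(L_{8,k}-L_{7,k}-L_{6,k}-L_{11,k})(\xi)=0 .
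\]
Since $\FB_\tau$ is connected, this completes the proof.\qed

\subsection{Test problems}
For $I\subset\{1,\dots,10\}$, a problem is \emph{of kind $I$} if it is killed by all split classes and by all $L_{i,k}$ with $i\notin I$.

\begin{lem}\label{lem:kind}
Symplectic problems are of kind $\{1,\dots,10\}$.
\end{lem}
\begin{proof}
We have $c_3=0$, so $L_{11,k}$ vanishes. A split class is obtained from a product of at least two relative virtual classes over $D$. By Proposition~\ref{prop:red}, the first one capped with $[D]$ lives on a space mapping to $0\in D$. The second therefore acts through its restriction to $0$. That restriction is the ordinary virtual class for $X$, which is zero.
\end{proof}

\begin{cor}\label{cor:test}
Let $\eta_{j,d}$, for $j\in I$ and $d\geqslant1$, be problems of kind $I$. Assume that $L_{i,k}(\eta_{j,d})=0$ for $k>d$, and that the matrix $(L_{i,d}(\eta_{j,d}))_{i,j\in I}$ is invertible for each $d$. Then a natural class which vanishes on all $\eta_{j,d}$ vanishes on all problems of kind $I$.
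\end{cor}
\begin{proof}
By compactness, only finitely many $L_{i,k}(\xi)$ are non-zero. Subtract multiples of the $\eta_{j,d}$ in descending order of $d$ until all vanish, and apply Theorem~\ref{thm:structure}.
\end{proof}

We will apply this to three natural classes. Using Chern characters with supports, cap $[M/B]^{\vir}$ with
\[
\ch_4(\BF)\boxtimes\ch_4(\BF),\qquad
\ch_5(\BF)\boxtimes\ch_3(\BF),\qquad
\ch_2(R\pi_*\BF)\cdot\ch_3(\BF)\boxtimes\ch_3(\BF)
\]
and push forward to $Z$. On $X$, Riemann-Roch and the normalization give
\begin{equation}\label{eq:grr}
\tau_1(1)=1,\qquad \tau_2(1)=-\tfrac1{12}\tau_0(c_2),\qquad \ch_2(R\pi_*\BF)=\tau_3(1)+\tfrac1{12}\tau_1(c_2).
\end{equation}
So on $\xi(X,\beta;\alpha,\alpha';\bg)$ these classes give the left sides of (iii), (iv) and (v). In (iv), $\alpha'$ enters as a further primary insertion. In (v), so do $\alpha$, $\alpha'$ and $\bg$.

The right sides also come from natural classes. A bracket of weight $w$, computed for empty $\bg$, is an integral over $\CC\times\CC$. Push it forward through the cycle $k\,f_*[C]$ and form the locally finite sum with coefficients $\mu(k)k^w$. Each $\gamma_i/z$ then contributes the factor $k$ required by \eqref{eq:bps}.

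Let $\Phi_3,\Phi_4,\Phi_5$ be the differences of the two sides. We have $\kappa_0(1)=0$, and $\kappa_1(1)=-2$ in genus $0$. Hence $\Phi_3=0$ becomes (ii) for $\alpha'=1$, and (i) for $\alpha=\alpha'=1$. A primary insertion of $H$ multiplies both sides by $H\cdot\beta$. So Theorem~\ref{thm:main} follows if $\Phi_3,\Phi_4,\Phi_5$ vanish on all symplectic problems.

\section{Four geometries}\label{sec:ex}
We check the formulae on the test problems. In the first three cases $\bg$ is empty and we use the orientations of \cite{COT}. They are compared with the canonical one in Section~\ref{sec:proof}.

\subsection{Product of $K3$ surfaces}
Let $X=S\times S'$ and let $\beta\in H_2(S,\BZ)$ be effective with $\beta^2=2l$. Let $\theta\in H^2(S)$ and $e=\theta\cdot\beta$. Define $N_0=N_0(l)$ and $N_1=N_1(l)$ by
\[
\sum_l N_0(l)q^l=q^{-1}\prod_{n\geqslant1}(1-q^n)^{-24},\qquad
\sum_l N_1(l)q^l=\Big(\sum_{n\geqslant1}\sum_{d\mid n}nd\,q^n\Big)\sum_l N_0(l)q^l .
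\]

\begin{prop}\label{prop:K3}
Formula \emph{(ii)} holds for $\alpha=1\otimes\pt$ and $\alpha=\pt\otimes1$. Formulae \emph{(iii)--(v)} hold for $\alpha=\alpha'=\theta$.
\end{prop}
\begin{proof}
By \cite[Thm.~6.7]{COT}, $M_\beta=M_S\times S'$ has reduced class $e(M_S)[S']-24\,c_{2l}(M_S)$. Put $N''=24N_1+(l-1)N_0$. Then \cite[Thm.~6.8]{COT} gives
\begin{gather*}
\dt{\tau_1(1\otimes\pt)}=N_0,\qquad \dt{\tau_1(\pt\otimes1)}=-24N_1,\\
\dt{\tau_2(\theta)}=eN'',\qquad \dt{\tau_3(1)}=N''.
\end{gather*}
By the normalization, $-\tau_1(\theta)$ is the image of $(e,\theta,e)\in(0,\beta,1)^\perp$ under the Mukai isometry. Its Beauville-Bogomolov square is thus $\theta^2-2e^2$. The Fujiki constant of $c_{2l}(M_S)$ is $N_1$ \cite[Thm.~5.2]{COT}, so
\[
\dt{\tau_1(\theta)^2}=-24N_1(\theta^2-2e^2).
\]

For stable maps we use the product formula \cite[\S6.1]{COT}. The genus $2$ class is zero. The genus $0$ class is a zero-cycle times $[S']$, so the Yau-Zaslow formula \cite{KMPS} gives
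\begin{gather*}
\bps{\kappa_1(1\otimes\pt)}_0=-2N_0,\qquad n_0(\theta c_2)=24eN_0,\\
\bps{\kappa_1(c_2)}_0=-48N_0,\qquad \bps{\kappa_0\kappa_0(\Delta)}_0=48lN_0.
\end{gather*}
Up to divisor insertions, the other genus $0$ brackets which occur are zero. In genus $1$, we have $n_1(1\otimes\pt)=0$. The multiple cover formula recalled in \cite[\S6.1]{COT} reads
\begin{equation}\label{eq:g1}
n_1(\pt\otimes1)=24N_1 .
\end{equation}
Hence $\nod=24(l+1)N_0$ and $n_2=24N_1-(l+1)N_0$. The claims follow by substitution.
\end{proof}

\begin{rmk}
Step 2 of \S\ref{sec:steps} needs \eqref{eq:g1} only for $d$ times the fiber of an elliptic fibration. There it is the count $\sum_{k\mid d}k$ of pointed \'etale covers of a general fiber. After that step, \emph{(ii)} itself gives \eqref{eq:g1} for all $\beta$.
\end{rmk}

\subsection{The embedded rational curve family}
Let $X=S^{[2]}$ for a $K3$ surface $S$. Let $\beta_0$ be the fiber class of the exceptional divisor $\CC=\BP(T_S)\to S$.

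\begin{prop}\label{prop:hilb}
Formulae \emph{(iii)--(v)} hold in all classes $d\beta_0$, for $\alpha=\alpha'$ a divisor.
\end{prop}
\begin{proof}
By \cite[Lem.~4.2]{COT} and Lemma~\ref{lem:omega}, a genus $0$ bracket of weight $w$ is $d^w$ times its value for $d=1$. The primary brackets of genus $1$ and $2$ vanish \cite[Lem.~4.3]{COT}. So the right sides vanish for $d>1$. In that case $M_{d\beta_0}$ is empty \cite[\S4.4]{COT}.

For $d=1$, we have $n_1=n_2=\nod=0$ \cite[\S4.3]{COT}. Moreover $M_{\beta_0}=S$ has reduced class $[S]$, and $\BF=\CO_\CC$. The formulae follow from $R\pi_*\BF=\CO$ and
\[
\ch(\BF)=[\CC]\cdot\big(1-\tfrac12\omega+\tfrac1{12}(\omega^2-c_2)+\cdots\big).\qedhere
\]
\end{proof}

On $\CC$ we have $\omega^2=-4c_2(S)$ and $c_2=c_2(S)-\omega^2$. So for $d=1$, we get $\sx=0$, $\br{\kappa_3(1)}_0=192$ and $\br{\kappa_1(c_2)}_0=-240$.

\subsection{Cotangent bundle of $\BP^2$}\label{sec:P2}
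Let $X=T^*\BP^2$, with hyperplane class $H$ and $c_2=-3H^2$. The space $M_d$ is the smooth projective moduli space of sheaves on $\BP^2$ \cite[Lem.~7.3]{COT}.

\begin{lem}\label{lem:P2}
The reduced class of $M_d$ vanishes for $d\geqslant3$.
\end{lem}
\begin{proof}
The reduced class is the Euler class of the real form of the reduced obstruction bundle. This bundle is equivariant for the maximal torus of $\mathrm{PGL}_3$. Let $F$ lie in a fixed component of dimension $n$, and let $\chi_0$ be the constant term of the character $\chi_X(F,F)$. The fixed part of the bundle has rank $2n+\chi_0-4$. If $\chi_0>4$, its Euler class vanishes for degree reasons. By localization, it suffices to show that $\chi_0\leqslant4$ forces $d\leqslant2$.

Linearize $F$. Let $V_p$ be the restriction of its $K$-theory class on $\BP^2$ to a fixed point $p$. Localization on $X$ gives
\[
\chi_X(F,F)=\sum_pV_p^\vee V_p .
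\]
So $\chi_0$ is the sum of the squares of all coefficients of the three Laurent polynomials $V_p$. Each $V_p$ has rank zero. If $p$ lies in the support, then $c_1(V_p)\neq0$, since the two tangent weights at $p$ are independent. Such a point contributes at least $2$.

Suppose $\chi_0\leqslant4$. Then the support is a single coordinate line $L$, with fixed points $p,q$. Moreover $V_p=u_p(1-w_p^{-d})$ and $V_q=u_q(1-w_q^{-d})$, where $u_p,u_q$ are characters and $w_p,w_q$ are the normal characters of $L$.

On the subtorus fixing $L$ pointwise, $V_p=V_q$ and $w_p=w_q\ne1$. So $u_p/u_q$ is a power of the tangent character of $L$. Hence $F$ has the $K$-theory class of $\CO_{dL}(j)$ for some $j\in\BZ$. Now $1=\chi(F)=d(3-d+2j)/2$ forces $d\mid2$.
\end{proof}

\begin{prop}\label{prop:P2}
In all degrees, \emph{(ii)} holds for $\alpha=H^2$, and \emph{(iii)--(v)} hold for $\alpha=\alpha'=H$.
\end{prop}
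\begin{proof}
By \cite[Prop.~7.1]{COT},
\[
\br{\kappa_0(H^2)^2}_{0,d}=\frac{(-1)^{d-1}}{d},\qquad
\br{\kappa_0(H^2)}_{1,d}=\frac{(-1)^{d-1}d}{8},\qquad
\br{\varnothing}_{2,d}=\frac{(-1)^{d-1}d^3}{128}.
\]
The diagonal restricts to $3H^2\otimes H^2$. By Lemma~\ref{lem:omega}, each bracket of weight $w$ in our formulae is $(-1)^{d-1}d^w$ times its value in degree one. So its double bracket is $-2^{w+1}$ times that value for $d=2$, and is zero for $d\geqslant3$. With Lemma~\ref{lem:P2}, this settles $d\geqslant3$.

In low degrees we obtain:
\[
\begin{array}{c|ccccccc}
d&\bps{\kappa_1(H^2)}_0&\bps{\kappa_1(H)^2}_0&\bps{\kappa_2(H)}_0&\bps{\kappa_3(1)}_0&n_1(H^2)&\nod&n_2\\\hline
1&1&1&-3&6&0&0&0\\
2&-1/4&-1/4&3/8&-3/8&-3/8&-27/16&0
\end{array}
\]
For $d\leqslant2$, the space $M_d$ is the linear system, and $\BF$ is the structure sheaf of the universal curve. Riemann-Roch gives $\tau_1(H)=(\frac32-d)\tau_0(H^2)$. Together with \cite[Prop.~7.5]{COT}, this gives the $\DT_4$ invariants:
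\[
\begin{array}{c|ccccc}
d&\tau_0(H^2)^2&\tau_1(H^2)&\tau_1(H)^2&\tau_2(H)&\tau_3(1)\\\hline
1&1&-1/2&1/4&-1/4&-1/8\\
2&-1&1/2&-1/4&-1/4&1/8
\end{array}
\]
The case $d=1$ is immediate. For $d=2$, the four formulae read
\[
\tfrac12=\tfrac18+\tfrac38,\qquad
-\tfrac14=-\tfrac1{16}+\tfrac38-\tfrac9{16},\qquad
-\tfrac14=\tfrac1{32}-\tfrac9{32},\qquad
\tfrac18-\tfrac18=0.\qedhere
\]
\end{proof}

\subsection{A local curve of genus $2$}
Let $C$ be a smooth curve of genus $2$ with point class $\theta$. Put $S=T^*C$ and $X=S\times\BC^2$. A two dimensional torus acts on $X$ preserving $\Omega$, with weight $t_1$ on the cotangent fibers and weights $t_2$ and $t_3=-t_1-t_2$ on $\BC^2$.

The connected cycles of degree $d$ over $C$ form the vector space $A_d\times\BC^2$, where $A_d$ is the Hitchin base. The Euler class of $A_d$ is $c\,t_1^a$, with $a=\dim A_d$ and $c>0$. Form the associated $X$-bundle over $\BP^{a+1}\times\BP^2$, so that $t_1,t_2$ become the hyperplane classes. Define the problem
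\[
\zeta_d=c^{-1}\,\mathrm{Thom}(A_d\times\BC^2)\cdot x_1^*\theta\cdot x_2^*\theta .
\]
To evaluate one of our classes on $\zeta_d$, compute the equivariant integral by localization, multiply by $t_1^at_2t_3$, and take the coefficient of $t_1^{a+1}t_2^2$.

The moduli space of sheaves is $M_S\times\BC^2$, where $M_S$ parametrizes stable Higgs bundles of rank $d$ and degree $d+1$. Its obstruction bundle has the maximal isotropic subbundle
\begin{equation}\label{eq:Lambda}
\Lambda=\Ext^2_S(F,F)\oplus\big(T_{M_S}\otimes\BC_{t_2}\big).
\end{equation}

\begin{prop}\label{prop:g2}
All split and linear classes vanish on $\zeta_d$, except that $L_{10,d}(\zeta_d)=1$. If $\Lambda$ is positively oriented, then $\Phi_3,\Phi_4,\Phi_5$ vanish on $\zeta_d$.
\end{prop}
\begin{proof}
The only non-constant stable maps of genus at most $2$ are the sections of $X\to C$. Their deformation and obstruction spaces are $H^0$ and $H^1$ of $\omega_C\oplus\CO^2$. The integral is therefore $t_1t_2^2t_3^2/(t_1^2t_2t_3)=t_2t_3/t_1$. This proves the first claim. The genus $2$ bracket with two insertions has weight $5$. So the right sides of (iii), (iv), (v) take the values $(2,1,-1)\cdot\mu(d)d^5$.

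The first summand of $\Lambda$ has weight $t_1$. The sheaf integral of an insertion $\mathsf{D}$ is therefore
\[
\frac{t_1}{t_2t_3}\int_{M_S}e(T_{M_S}\otimes\BC_{t_2})\,\mathsf{D}.
\]
Let $J$ be the Jacobian of $C$, and let $M'$ be the space of trace free Higgs bundles with fixed determinant. Pull back along the \'etale cover $J\times H^0(\omega_C)\times M'\to M_S$ of degree $d^4$. Since $T_J$ is trivial and $\mathsf{D}$ has degree $4$, only the restriction of $\mathsf{D}$ to $J$ contributes. The integral becomes
\[
\frac{t_2t_3}{t_1}\cdot\frac{\mathsf{I}}{d^4}\int_J\mathsf{D},\qquad
\mathsf{I}=\int_{M'}e(T_{M'}\otimes\BC_{t_2}).
\]

Over $J$, the family is a fixed rank $d$ bundle tensored with the Poincar\'e bundle. Its direct image has Chern character $1-d\Theta$, where $\Theta^2=2$. The normalization multiplies by $e^{d\Theta}$. Thus
\[
\tau_0(\theta)=d,\qquad \tau_1(\theta)=d^2\Theta,\qquad \tau_2(\theta)=\tfrac12d^3\Theta^2,\qquad \ch_2(R\pi_*\BF)=-\tfrac12d^2\Theta^2 .
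\]
For our three insertions, $\int_J\mathsf{D}=(2,1,-1)\cdot d^4$.

Finally, $\mathsf{I}$ is a polynomial in $t_2/t_1$, and $\zeta_d$ extracts its constant term. That term is the Euler characteristic of $M'$. The space $M'$ is diffeomorphic to the twisted $\mathrm{SL}_d$ character variety of $C$. By Mereb \cite{Me}, this variety has Euler characteristic $\mu(d)d^{4g-3}$ in genus $g\geqslant2$. Here that is $\mu(d)d^5$, as required.
\end{proof}

\section{Proof of the correspondence}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:steps}
We apply Corollary~\ref{cor:test} three times, using Lemma~\ref{lem:kind}. Apart from the $\zeta_d$, each test is a sequence of symplectic problems in the multiples $d\beta_0$ of a primitive class. On these, $L_{i,k}$ vanishes unless $k\mid d$, and $L_{i,d}$ is computed in class $\beta_0$.

\medskip\noindent\textbf{Step 1: Formula (i) and the signs.}
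A symplectic problem with $\alpha=\alpha'=1$ is of kind $\{1\}$. Take $X=S\times S'$, the class $\beta_0$ of a smooth rational curve in $S$, and $\bg=(\theta\otimes\pt)$ with $\theta\cdot\beta_0\neq0$. Then $L_{1,d}=4d\,(\theta\cdot\beta_0)\neq0$.

For $d>1$, both sides of (i) vanish. For $d=1$ they agree up to sign. We reverse all canonical orientations simultaneously if necessary, so that they agree. Corollary~\ref{cor:test} now proves (i) for all $X$, including $T^*\BP^2$.

Consider the moduli spaces with non-zero reduced class in Propositions~\ref{prop:K3}, \ref{prop:hilb} and \ref{prop:P2}. Each is connected and has a non-zero primary invariant. Each satisfies (i) for the orientation of \cite{COT}. So that orientation is the one just fixed.

It remains to check that \eqref{eq:Lambda} is positive. On $S\times S'$, define $\Lambda$ in the same way, using any tangent line of $S'$. The vector $e$ of Proposition~\ref{prop:red} spans $\Ext^2_S(F,F)$. The coefficient of $[S']$ in the reduced class is $+e(M_S)$. So $\Lambda$ is positive. By compatibility with open embeddings, it is also positive on $S\times\BC^2$.

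Choose a $K3$ surface $S$ containing the genus $2$ curve $C$, and deform it to the normal bundle $T^*C$. Keep fixed a stable bundle on $C$ of rank $d$ with $\chi=1$. Along this deformation $\Lambda$ varies continuously. Since the Higgs moduli space is connected, $\Lambda$ is positive on all of it.

\medskip\noindent\textbf{Step 2: Formula (ii).}
A symplectic problem with $\alpha'=1$ is of kind $\{1,2,3\}$. For empty $\bg$, the values of $L_{1,d},L_{2,d},L_{3,d}$ in class $d\beta_0$ are
\[
-2\br{\kappa_1(\alpha)}_{0,\beta_0},\qquad -2\br{\kappa_0(\alpha)\sx}_{0,\beta_0},\qquad \br{\kappa_0(\alpha)}_{1,\beta_0}.
\]
On $S\times S'$ with $\beta_0$ an elliptic fiber, $\alpha=1\otimes\pt$ gives $(96,0,0)$ and $\alpha=\pt\otimes1$ gives $(0,0,24)$. On $T^*\BP^2$, the class $\alpha=H^2$ gives $(-2,6,\frac18)$. These vectors are independent. So Propositions~\ref{prop:K3} and \ref{prop:P2} prove (ii) for all $X$.

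\medskip\noindent\textbf{Step 3: Formulae (iii)--(v).}
Take $I=\{1,\dots,10\}$. The first four tests are the three of Step 2, and $T^*\BP^2$ with $(\alpha,\alpha')=(1,H^2)$. Their vectors span the coordinates $1,\dots,4$ and vanish in the others.

On these four tests, $\Phi_3$ vanishes by (ii), and both sides of $\Phi_5$ are zero. Both sides of $\Phi_4$ are zero if $\alpha'=1$. If $\alpha=1$, then $\Phi_4$ reduces to (i) by \eqref{eq:grr} and Lemma~\ref{lem:omega}.

The other six tests have $\alpha=\alpha'=\theta$, a divisor with $\theta\cdot\beta_0\ne0$. After division by $(\theta\cdot\beta_0)^2$, their values on $L_{5,d},\dots,L_{10,d}$ are as follows.
\[
\begin{array}{l|cccccc}
&\br{\sx^2}_0&\br{\kappa_1(c_2)}_0&\br{\kappa_3(1)}_0&\br{\kappa_0\kappa_0(\Delta)}_0&\br{\sx}_1&\br{\varnothing}_2\\\hline
S\times S',\ l=-1,0,1&0&-48N_0&0&48lN_0&576N_1&0\\
S^{[2]}&0&-240&192&-48&0&0\\
T^*\BP^2&9&-3&6&3&-3/8&1/128\\
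\zeta_d&0&0&0&0&0&1
\end{array}
\]
Here $\beta_0^2=2l$ in the first row. The three vectors $(N_0,lN_0,N_1)$ are $(1,-1,0)$, $(24,0,1)$ and $(324,324,30)$, with determinant $72$. So the $6\times6$ matrix is invertible.

By Propositions~\ref{prop:K3}, \ref{prop:hilb}, \ref{prop:P2} and \ref{prop:g2}, the classes $\Phi_3,\Phi_4,\Phi_5$ vanish on these tests for all $d$. Corollary~\ref{cor:test} shows that they vanish on every symplectic problem.\qed

\subsection{Proof of Corollary~\ref{cor:main}}\label{sec:all}
For primitive $\beta$, double and single brackets agree. So (i), (ii) and (v) contain the conjecture. It remains to determine every descendent invariant.

Suppose first that $H^1(X)=0$. By \eqref{eq:grr}, we can eliminate $\tau_1(1)$ and $\tau_2(1)$. Every other $\tau_1(\gamma)$ has degree at least $2$. Every other $\tau_k(\gamma)$ with $k\geqslant2$ has degree at least $4$. So each monomial of degree $4$ is covered by Theorem~\ref{thm:main}.

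If $H^1(X)\neq0$, let $A=\mathrm{Aut}^0(X)$. This is an abelian variety, and $A\to\Alb(X)$ is an isogeny. Call its kernel $G$. The form $\sigma$ is non-degenerate on the holomorphic vector fields, since these are the holonomy invariant ones. So $\dim A$ is $2$ or $4$. Let $m\colon A\times X\to X$ be the action. For a descendent polynomial $\mathsf{D}$, define $\mathsf{D}_A\in H^*(A)$ by the slant products
\[
\tau_0(\gamma)\mapsto m^*\gamma/\beta,\qquad \tau_1(\gamma)\mapsto m^*\gamma/[\mathrm{pt}],\qquad \tau_k(\gamma)\mapsto0\quad(k\geqslant2).
\]
The next proposition reduces all invariants to (ii) and so finishes the proof. The slicing argument follows Gulbrandsen \cite{Gu}.

\begin{prop}
If $\dim A=4$, all $\DT_4$ invariants vanish. If $\dim A=2$ and $\eta\in H^4(X)$ is the pullback of the point class of $\Alb(X)$, then
\[
\dt{\mathsf{D}}_\beta=\frac{\dt{\tau_1(\eta)}_\beta}{|G|}\int_A\mathsf{D}_A .
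\]
\end{prop}
\begin{proof}
Send $F$ to the determinant of its Fourier-Mukai transform on $\mathrm{Pic}^0(X)$. This maps $M_\beta$ to a torsor under $\Alb(X)$, and the map is $A$-equivariant because $\chi(F)=1$. If $M_0$ is a fiber, then $M_\beta=(A\times M_0)/G$.

The self-dual complex $\BE$ is $A$-equivariant, so it has a resolution pulled back from $[M_0/G]$. The cone, the cosections and the orientation are $A$-invariant. Hence the reduced class is the flat pullback of a class of dimension $2-\dim A$ on $[M_0/G]$. It is zero if $\dim A=4$, and a rational combination of orbits if $\dim A=2$.

Along any orbit, $\mathsf{D}$ pulls back to $\mathsf{D}_A$. So $\dt{\mathsf{D}}_\beta$ is a fixed multiple of $\int_A\mathsf{D}_A$. The multiple is determined by $\int_A\tau_1(\eta)_A=|G|$.
\end{proof}

\end{document}
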